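\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{nummer}{ }[section]
\newtheorem*{mainthm}{\sc Main Theorem}
\newtheorem{prp}[nummer]{\sc Proposition}
\newtheorem{lem}[nummer]{\sc Lemma}
\newtheorem{fct}[nummer]{\sc Fact}
\newtheorem{cor}[nummer]{\sc Corollary}
\newtheorem{defi}[nummer]{\sc Definition}
\newenvironment{claim}[1]{\par\medskip\noindent\textsc{Claim#1.}\space\itshape}{\par\medskip}
\renewcommand{\qedsymbol}{$\dashv$}

\newcommand{\U}{\mathcal{U}}
\newcommand{\gU}{\langle\mathcal{U}\rangle}
\newcommand{\W}{\mathcal{V}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\gd}{\mathbf{g}}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\RK}{\leq_{\mathrm{RK}}}
\DeclareMathOperator{\dom}{dom}
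\DeclareMathOperator{\cf}{cf}

\begin{document}

\begin{center}
{\Large\sc A least ultrafilter in the Rudin--Keisler ordering}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\small {\bf Abstract.}
We prove that, consistently, there is a Ramsey ultrafilter which is an image of every non-principal ultrafilter on $\omega$. Thus the Rudin--Keisler ordering may have a least element, and \textsf{ZFC} does not prove that every ultrafilter is incomparable with some other ultrafilter. This settles a long-standing problem on $\beta\omega$. The model is a forcing extension of $\mathbf{L}$ and has $2^{\mathfrak c}$ near-coherence classes of ultrafilters.}
\end{quote}

\begin{quote}
{\small {\bf key-words\/}: Rudin--Keisler ordering, Ramsey ultrafilter, near-coherence, iterated forcing\\
{\bf 2020 Mathematics Subject Classification\/}: {\bf 03E35}\ 03E05\ 54D80}
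\end{quote}

\setcounter{section}{-1}
\section{Introduction}

All ultrafilters below are on $\omega$. They are non-principal, except that an image $f(\W):=\{X\subseteq\omega: f^{-1}[X]\in\W\}$ under a function $f\in{}^\omega\omega$ may be principal. The \textit{Rudin--Keisler ordering} is given by $\U\RK\W$ if $\U=f(\W)$ for some $f$. Allowing only finite-to-one functions gives the \textit{Rudin--Blass ordering}, and two ultrafilters are \textit{nearly coherent} if they have a common Rudin--Blass lower bound. The minimal elements of the Rudin--Blass ordering are the $Q$-points. The minimal elements of the Rudin--Keisler ordering are the Ramsey ultrafilters, which we handle by means of the following game (the players are named as in~\cite{cst}).

\begin{defi}
In round $m\in\omega$ of the ultrafilter game for $\W$, the Maiden chooses a set $X_m\in\W$, and Death then chooses a number $a_m\in X_m$ above all his earlier choices. The play is won by Death if $\{a_m:m\in\omega\}\in\W$, and by the Maiden otherwise.
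\end{defi}

Each of the two orderings can have a unique minimal element up to isomorphism. Shelah~\cite[Ch.~VI, \S5]{proper} constructed a model with a unique Ramsey ultrafilter. Halbeisen, Horvath and Shelah~\cite{hhs} constructed one with a unique $Q$-point and $2^{\mathfrak c}$ near-coherence classes, and Halbeisen, Horvath and \"Ozalp~\cite{hho} obtained any finite number of $Q$-points. One may then ask whether a unique minimal element can be a \textit{least} element. For the Rudin--Blass ordering it cannot: a least element would be a $Q$-point and would make all ultrafilters nearly coherent, and these two conclusions contradict each other by Blass~\cite{blass}.

For the Rudin--Keisler ordering, the question is a special case of a well-known problem:
\begin{center}
\textit{Is every ultrafilter Rudin--Keisler incomparable with some ultrafilter?}
\end{center}
Hart and van Mill~\cite[Section~7]{hvm} date this problem to the introduction of the ordering itself (see also~\cite{hvm90} and~\cite[Section~10]{goto}). Kunen~\cite{kunen} proved in \textsf{ZFC} that there are two incomparable ultrafilters, and Shelah and Rudin~\cite{sr} found $2^{\mathfrak c}$ pairwise incomparable ones. Neither construction allows one of the ultrafilters to be prescribed. By work of Hindman~\cite{hindman}, the answer is positive if $\mathfrak u=\mathfrak c$. He also found an ultrafilter incomparable with any given one of character $\mathfrak c$ when $\mathfrak c$ is singular, and Butkovi\v{c}ov\'a~\cite{but} did so when $2^{<\mathfrak c}>\mathfrak c$. In the other direction, Blass and Shelah~\cite{bs} showed that the ordering may be downward directed. In their model all ultrafilters are nearly coherent, so there are no minimal elements at all.

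We show that the Rudin--Keisler ordering may have a least element. The problem is therefore undecidable in \textsf{ZFC}. Our model has $2^{\mathfrak c}$ near-coherence classes,\footnote{This is unavoidable. A least ultrafilter has character $\mathfrak u$, and it is a Ramsey ultrafilter, so its character is at least $\mathfrak d$. By Banakh and Blass~\cite{bb}, $\mathfrak d\leq\mathfrak u$ gives $2^{\mathfrak c}$ near-coherence classes.} so it also shows that downward directedness of the Rudin--Keisler ordering does not imply that all ultrafilters are nearly coherent.

Here is the plan. We preserve a Ramsey ultrafilter $\U$ with generators $U_\alpha$, $\alpha\in\omega_1$. If $\W$ is not above $\U$, then there are $\omega_1$ increasingly coarse partitions of sets in $\W$ into $\W$-small blocks, such that in each partition the blocks indexed by some member of $\U$ are empty. The empty blocks leave room for a fusion argument that preserves $\U$. We force twice with the same partitions. The first forcing adds $\omega_1$ subsets of $\omega$, and $\W$ has to choose between each of them and its complement. With the help of a Kurepa tree, we find uncountably many chosen sets $X_\alpha\in\W$ of which only finitely many are relevant to any given block. This allows the second forcing to add one function that maps each $X_\alpha$ into $U_\alpha$, up to a $\W$-small set.

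Several ingredients have earlier sources. Forcing with coarser and coarser partitions into small infinite sets goes back to Shelah's model without nowhere dense ultrafilters~\cite{nwd}. Fusion by means of the ultrafilter game is used in~\cite[Ch.~VI]{proper} and in~\cite{hhs}. We obtain generic conditions only for models guessed by a fixed $\diamondsuit$-sequence, in the spirit of Shelah's oracles and preservation theorems~\cite[Ch.~IV and Ch.~XVIII, \S3]{proper}. For this reason we prove the iteration theorem we need. Its limit step adapts the preservation arguments for ${}^\omega\omega$-bounding and for $P$-points (see~\cite{abraham} and~\cite{bs}), and the proof of the chain condition follows~\cite{abraham}.

\section{Definitions and Preliminaries}

\begin{fct}[{e.g., see~\cite{cst}}]\label{fct:ramsey}
For an ultrafilter $\W$, the following are equivalent:
\begin{itemize}
\item[(i)] $\W$ is a Ramsey ultrafilter.
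\item[(ii)] For all sets $X_a\in\W$, $a\in\omega$, there is $A\in\W$ such that $a'\in X_a$ whenever $a<a'$ are in $A$.
\item[(iii)] No strategy of the Maiden wins all plays of the ultrafilter game for $\W$.
\end{itemize}
\end{fct}

The ground model $\V$ is the constructible universe. We use only that it satisfies \textsf{GCH} and $\diamondsuit$ and contains a Kurepa tree (see~\cite{jech}). We write $\omega_1$ for $\omega_1^{\V}$, and $\F$ for the set of non-empty finite subsets of $\omega_1$. For partial functions $s$ and $t$, let
\[\Delta(s,t):=\{\alpha\in\dom s\cap\dom t: s(\alpha)\neq t(\alpha)\}.\]

Fix in $\V$ a Ramsey ultrafilter $\U$ and a $\subseteq^*$-decreasing sequence $\langle U_\alpha:\alpha\in\omega_1\rangle$ in $\U$ such that each member of $\U$ almost contains some $U_\alpha$. In a forcing extension, $\gU$ is the filter generated by $\U$. A set is \textit{positive} if it meets every member of $\U$, and \textit{for $\U$-almost all $a$} means for all $a$ in some member of $\U$.

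\begin{lem}\label{lem:kurepa}
In $\V$ there are functions $e_\delta:\delta\to2$, $\delta\in\omega_1$, and a family $\mathcal B$ of partial functions from $\omega_1$ to $2$ such that:
\begin{itemize}
\item[(i)] $\Delta(e_\xi,e_\delta)$ is finite for all $\xi,\delta\in\omega_1$.
\item[(ii)] $\Delta(e_\delta,b)$ is finite for all $\delta\in\omega_1$ and $b\in\mathcal B$.
\item[(iii)] In any extension preserving $\omega_1$ and $\omega_2$, for every $e:\omega_1\to2$ there is $b\in\mathcal B$ such that $\Delta(e,b)$ is uncountable.
\end{itemize}
\end{lem}

\begin{proof}
A Kurepa tree gives a set $\mathcal K\subseteq{}^{\omega_1}2$ of size $\omega_2$ such that $K_\delta:=\{z\rest\delta:z\in\mathcal K\}$ is countable for all $\delta\in\omega_1$. We construct functions $g_\delta:\bigcup_{\eta<\delta}K_\eta\to2$ such that $\Delta(g_\xi,g_\delta)$ is finite for $\xi<\delta$, and such that each $t\in K_\delta$ satisfies $g_\delta(t\rest\eta)=t(\eta)$ for all but finitely many $\eta<\delta$.

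Let $g_0=\emptyset$, and let $g_{\delta+1}$ be any extension of $g_\delta$. For limit $\delta$, write $K_\delta=\{t_i:i\in\omega\}$. Choose $0=\delta_0<\delta_1<\dots$ cofinal in $\delta$ such that distinct members of $\{t_i:i<m\}$ have distinct restrictions to $\delta_m$. On $K_\eta$, for $\delta_m\leq\eta<\delta_{m+1}$, let $g_\delta$ agree with $g_{\delta_{m+1}}$, except that $g_\delta(t_i\rest\eta):=t_i(\eta)$ for $i<m$. For each $m$ this changes only finitely many values, so $g_\delta$ is as required.

Enumerate $\bigcup_{\delta\in\omega_1}K_\delta$ without repetitions as $\langle s_\alpha:\alpha\in\omega_1\rangle$. Given $\delta$, choose $\gamma$ with $\{s_\alpha:\alpha<\delta\}\subseteq\dom g_\gamma$, and put $e_\delta(\alpha):=g_\gamma(s_\alpha)$. For $z\in\mathcal K$, put $b_z(\alpha):=z(\dom s_\alpha)$ whenever $s_\alpha\subseteq z$. Let $\mathcal B:=\{b_z:z\in\mathcal K\}$. Then (i) and (ii) hold. If $\Delta(e,b_z)$ is countable, then $z$ can be recovered by recursion from $e$ and a sufficiently long countable initial segment of $z$. For a given $e$, this is possible for at most $\omega_1$ of the $z\in\mathcal K$, which proves (iii).
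\end{proof}

Fix such $e_\delta$ and $\mathcal B$. A \textit{ladder} at an infinite $\delta\in\omega_1$ is a sequence $c(0)\subseteq c(1)\subseteq\dots$ in $\F$ with union $\delta$ such that
\begin{equation}\label{eq:ladder}
\Delta(e_\delta,e_{\max c(a)})\subseteq c(a)\quad\text{for all }a\in\omega.
\end{equation}
The next definition refers to a sequence of ladders $\bar c=\langle c_\delta:\omega\leq\delta<\omega_1\rangle\in\V$. It will be used both in $\V$ and in forcing extensions. Let $\chi$ be a sufficiently large regular cardinal.

\begin{defi}
A request is a partial function $H$ from $\F\times\omega$ to $[\omega_1]^{<\omega}$ such that $\{a:\langle u,a\rangle\in\dom H\}$ is positive for every $u\in\F$. For a ladder $c$, let
\[Z_c(H):=\{a\in\omega: H(c(a),a)\text{ is defined and is a subset of }c(a+1)\}.\]
A model is a countable $N\prec\mathcal H_\chi$ containing $\U$, $\langle U_\alpha:\alpha\in\omega_1\rangle$, $\langle e_\delta:\delta\in\omega_1\rangle$ and $\bar c$. It is good if $\delta:=N\cap\omega_1<\omega_1$ and $Z_{c_\delta}(H)\in\gU$ for every request $H\in N$.
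\end{defi}

When $N$ is understood, we write $Z(H)$ for $Z_{c_\delta}(H)$.

\begin{lem}\label{lem:oracle}
The sequence $\bar c$ can be chosen so that, in $\V$, every element of $\mathcal H_\chi$ belongs to a good model.
\end{lem}

\begin{proof}
Define a \textit{request on $\delta$} like a request, with $\delta$ in place of $\omega_1$. We first show that for any requests $H_i$, $i\in\omega$, on an infinite $\delta\in\omega_1$, there is a ladder $c$ at $\delta$ with all $Z_c(H_i)$ in $\U$.

Call a non-empty finite $u\subseteq\delta$ \textit{closed} if $\Delta(e_\delta,e_{\max u})\subseteq u$. Each non-empty finite $u\subseteq\delta$ has the closed superset $u\cup\Delta(e_\delta,e_{\max u})$. Enumerate $\delta$ in type $\omega$ and let $u_0$ be closed. In round $m$ of the ultrafilter game, the Maiden plays the set of all $a$ such that $H_i(u_m,a)$ is defined for all $i\leq m$. After Death's answer $a_m$, she chooses a closed $u_{m+1}$ which includes $u_m$, the sets $H_i(u_m,a_m)$ for $i\leq m$, and the $m$-th element of $\delta$. Take a play won by Death. Put $c(a):=u_m$, where $m$ is least with $a\leq a_m$. Then $a_m\in Z_c(H_i)$ for all $m\geq i$.

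By $\diamondsuit$, there are countable sets $\mathcal R_\delta$ of requests on $\delta$ with the following property: for every sequence $\langle H_\alpha:\alpha\in\omega_1\rangle$ of requests, there are stationarily many $\delta$ such that the restrictions to $\delta$ of all $H_\alpha$, $\alpha<\delta$, belong to $\mathcal R_\delta$. Choose $c_\delta$ for $\mathcal R_\delta$ as above. Now let $\langle N_\delta:\delta\in\omega_1\rangle$ be a continuous $\in$-chain of models containing a given set, and let $\langle H_\alpha:\alpha\in\omega_1\rangle$ list the requests in its union. For club many $\delta$, we have $N_\delta\cap\omega_1=\delta$, and the requests in $N_\delta$ are the $H_\alpha$ with $\alpha<\delta$. Hence some $N_\delta$ is good.
\end{proof}

Fix such a sequence $\bar c$.

\begin{lem}\label{lem:goodramsey}
If a forcing extension of $\V$ contains a good model, then in this extension $\omega_1$ is uncountable and $\gU$ is a Ramsey ultrafilter.
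\end{lem}

\begin{proof}
Let $N$ be good and $c:=c_{N\cap\omega_1}$. Since $\omega_1\not\subseteq N$, it is uncountable. Let $X\in N$ be positive, and let $H$ be the function with domain $\F\times X$ and constant value $\emptyset$. Then $X=Z(H)\in\gU$. By elementarity, every positive set is in $\gU$, so $\gU$ is an ultrafilter.

Let $\langle X_k:k\in\omega\rangle\in N$ be a sequence in $\gU$. Put $H(u,a):=\emptyset$ if $a\in\bigcap_{k\leq|u|}X_k$, and leave $H(u,a)$ undefined otherwise. Choose $A\in\U$ with $A\subseteq Z(H)$. Using Fact~\ref{fct:ramsey} in $\V$, shrink $A$ so that $|c(a')|\geq a$ for all $a<a'$ in $A$. Then $a'\in X_a$ for all such pairs. By elementarity, $\gU$ satisfies Fact~\ref{fct:ramsey}(ii).
\end{proof}

\begin{defi}
Let $N$ be a good model and $\PP\in N$ a forcing notion. A generic filter $G\subseteq\PP$ is $N$-generic if it meets $D\cap N$ for every dense $D\in N$. It is $N$-good if, in addition, $N[G]$ is a good model. A condition is $N$-generic, or $N$-good, if it forces the generic filter to be so.

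We call $\PP$ $\bar c$-proper if, for every good model $N$ with $\PP\in N$, each $p\in\PP\cap N$ has an $N$-good extension.
\end{defi}

We use without comment that $N[G]$ is an elementary submodel of the $\mathcal H_\chi$ of the extension, and that for $N$-generic $G$, every element of $N[G]$ which lies in the ground model is in $N$.

Let $N$ be good and $\PP\in N$. A \textit{nested sequence} is a sequence $\langle\dot H_m:m\in\omega\rangle$ of $\PP$-names, each belonging to $N$, such that $\PP$ forces that the $\dot H_m$ are requests with $Z(\dot H_{m+1})\subseteq Z(\dot H_m)$. A condition \textit{answers} this sequence if it is $N$-generic and forces $Z(\dot H_m)\in\gU$ for all $m$.

\begin{lem}\label{lem:criterion}
Suppose that for every nested sequence, each $p\in\PP\cap N$ has an extension answering it. Then there is a nested sequence such that every condition answering it is $N$-good.
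\end{lem}

\begin{proof}
Let $\dot X\in N$ be a name for a positive set. As in the previous proof, there is a name $\dot H\in N$ for a request with $Z(\dot H)=\dot X$. Applying the hypothesis to the constant sequence, we see that each $p\in\PP\cap N$ has an extension forcing $\dot X\in\gU$. By elementarity, $\PP$ forces that $\gU$ is an ultrafilter. So it is forced that the pointwise union of finitely many requests, defined on the intersection of their domains, is a request.

List all names in $N$ that are forced to be requests, and let $\dot H_m\in N$ name the pointwise union of the first $m+1$ of them. Every request in $N[G]$ has a name in this list, so this nested sequence works.
\end{proof}

\paragraph{Blocks.}
For the rest of this section we work in any forcing extension of $\V$ in which $\omega_1$ is uncountable. For $u\in\F$, put
\[\nu(u):=\min\Big(\bigcap_{\alpha\in u}U_\alpha\setminus|u|\Big),\qquad
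M(u):=\{t\in{}^{\max u+1}2:\Delta(t,e_{\max u})\subseteq u\}.\]
The set $M(u)$ is finite and non-empty.

Let $\bar A=\langle A_\delta:\omega\leq\delta<\omega_1\rangle$ be a sequence of members of $\U$. We associate with $\bar A$ sets $Y(u)\subseteq\omega$ for $u\in\F$, and finite sets $d_\delta(n)\subseteq\delta$ for $\delta\in\omega_1$ and $n\in\omega$. We abbreviate
\[d(u,n):=u\cup d_{\max u}(n).\]
For $u\subseteq\omega$ let $Y(u):=\omega\setminus|u|$, and for finite $\delta$ let $d_\delta(n):=\emptyset$. Now let $\delta$ be infinite, and assume that everything has been defined below $\delta$. The \textit{$\delta$-blocks} $E^\delta_a$ and the \textit{tails} $Y^\delta_j$ are
\[E^\delta_a:=\begin{cases}Y(c_\delta(a))\setminus Y(c_\delta(a+1))&\text{if }a\notin A_\delta,\\ \emptyset&\text{if }a\in A_\delta,\end{cases}
\qquad Y^\delta_j:=\bigcup_{a\geq j}E^\delta_a.\]
The $\delta$-blocks are pairwise disjoint by (Y1) below. Let $d_\delta(n):=d(c_\delta(a),n)$ for $n\in E^\delta_a$, and $d_\delta(n):=\emptyset$ for $n\notin Y^\delta_0$. Finally, for $u$ with $\max u=\delta$, by recursion on $|u|$, let $Y(u):=Y^\delta_j$ for the least $j$ which makes the following true:
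\begin{itemize}
\item[(Y1)] $Y(u)\cap|u|=\emptyset$, and $Y(u)\subseteq Y(u')$ for all non-empty $u'\subsetneq u$.
\item[(Y2)] For every infinite $\xi\in u$, the set $Y(u)$ is a union of $\xi$-blocks, and whenever $\emptyset\neq E^\xi_i\subseteq Y(u)$:
\begin{itemize}
\item[(a)] $i\geq|u|$ and $\nu(c_\xi(i))\geq\nu(u)$,
\item[(b)] every $t\in M(u)$ extends a member of $M(c_\xi(i))$,
\item[(c)] $d(u,n)\cap\xi=d_\xi(n)$ for all $n\in E^\xi_i$.
\end{itemize}
\end{itemize}

\begin{lem}
All sufficiently large $j$ satisfy {\rm(Y1)} and {\rm(Y2)}.
\end{lem}

\begin{proof}
Let $\xi\in c_\delta(a)$ be infinite. By (Y2) for $c_\delta(a)$ and $c_\delta(a+1)$, the block $E^\delta_a$ is a union of $\xi$-blocks of index at least $|c_\delta(a)|$, and $d_\delta(n)\cap\xi=d_\xi(n)$ for $n\in E^\delta_a$. Hence, for each infinite $\xi\leq\delta$ and each $i_0$, all sufficiently late tails $Y^\delta_j$ are unions of $\xi$-blocks of index at least $i_0$. Since $\bigcap_jY^\delta_j=\emptyset$ and $\nu(c_\xi(i))\geq|c_\xi(i)|\to\infty$, this gives (Y1) and (a).

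For $t\in M(u)$, the set $\Delta(t,e_\xi)$ is a finite subset of $\xi$. So it is contained in $c_\xi(i)$ for large $i$, and (b) follows from~\eqref{eq:ladder}. If $u\cap\delta\subseteq c_\delta(j)$, then $d(u,n)=d_\delta(n)\cup\{\delta\}$ for $n\in Y^\delta_j$, which gives (c).
\end{proof}

\paragraph{The forcing notion.}
A generic function will be assembled from finitely many options on each block.

\begin{defi}
A pattern system for $\bar A$ is a function $\Pi$ which assigns to each $u\in\F$ a non-empty finite set $\Pi(u)$ of partial functions from $(\max u+1)\times\omega$ to $\omega$, such that:
\begin{itemize}
\item[{\rm(P)}] If $\xi\in u$ is infinite, $\emptyset\neq E^\xi_i\subseteq Y(u)$ and $\pi\in\Pi(u)$, then $\pi\rest(\xi\times E^\xi_i)$ is contained in a member of $\Pi(c_\xi(i))$.
\end{itemize}
The options on $E^\delta_i$ are the members of
\[O^\delta_i:=\{\pi\rest(\delta\times E^\delta_i):\pi\in\Pi(c_\delta(i))\}.\]
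A $(\delta,j)$-mixture is a function $\bigcup_{i\geq j}o_i$, where $o_i\in O^\delta_i$ for all $i\geq j$.
\end{defi}

Let $\Omega$ be the compact space of all functions from $\omega_1\times\omega$ to $\omega+1$, where $\omega+1$ has the order topology. For a partial function $\sigma$, let $[\sigma]$ be the closed set $\{x\in\Omega:\sigma\subseteq x\}$.

\begin{defi}
A set $T\subseteq\Omega$ is $(\delta,j)$-full if it is closed, membership of $x$ in $T$ depends only on $x\rest(\delta\times\omega)$, and $T\cap[\sigma]\neq\emptyset$ for every $(\delta,j)$-mixture $\sigma$. The forcing notion $\QQ(\bar A,\Pi)$ consists of the sets which are $(\delta,j)$-full for some infinite $\delta\in\omega_1$ and some $j\in\omega$, ordered by inclusion.
\end{defi}

Under \textsf{CH}, this forcing notion has size at most $\omega_1$. Clearly, a $(\delta,j)$-full set is $(\delta,j')$-full for all $j'\geq j$.

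\begin{lem}\label{lem:basic}
Let $\QQ=\QQ(\bar A,\Pi)$.
\begin{itemize}
\item[(i)] If $T$ is $(\xi,j)$-full, $\xi\in c_\delta(a)$ and $|c_\delta(a)|\geq j$, then $T$ is $(\delta,a)$-full.
\item[(ii)] If $T,T_0,\dots,T_k\in\QQ$ and $T\subseteq T_0\cup\dots\cup T_k$, then $\{T_0,\dots,T_k\}$ is predense below $T$.
\end{itemize}
\end{lem}

\begin{proof}
(i) For $a'\geq a$, the block $E^\delta_{a'}\subseteq Y(c_\delta(a'))$ is a union of $\xi$-blocks of index at least $j$. By (P), the restriction of a $(\delta,a)$-mixture to $\xi\times\omega$ is therefore contained in a $(\xi,j)$-mixture. Coordinates outside $\xi\times\omega$ do not affect membership in $T$.

(ii) The hypothesis passes to extensions of $T$, so it is enough to show that some $T\cap T_l$ is a condition. By (i), choose $\delta$ and $j$ such that all the given conditions are $(\delta,j)$-full. Consider the compact space $K:=\prod_{i\geq j}O^\delta_i$. Let $K_l$ be the set of sequences in $K$ whose union has an extension in $T\cap T_l$. It is closed, being the projection of a closed subset of $K\times\Omega$. The finitely many sets $K_l$ cover $K$, so one of them has non-empty interior. This $K_l$ contains all sequences beginning with some fixed $\langle o_i:j\leq i<j'\rangle$, and then $T\cap T_l$ is $(\delta,j')$-full.
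\end{proof}

Say that $x\in\Omega$ \textit{follows $\Pi$ at $\delta$} if, for all but finitely many $i$, it extends a $\subseteq$-maximal member of $O^\delta_i$.

\begin{lem}\label{lem:generic}
Let $C\subseteq\omega_1$ be unbounded. Then $\QQ(\bar A,\Pi)$ forces that some $x\in\Omega$ follows $\Pi$ at unboundedly many $\delta\in C$.
\end{lem}

\begin{proof}
Let $R_{\delta,j}$ be the closed set of all $x$ which extend a maximal member of $O^\delta_i$ for every $i\geq j$. Any condition $T$ is $(\delta,j)$-full for all sufficiently large $\delta\in C$ and suitable $j$. Then $T\cap R_{\delta,j}$ is $(\delta,j)$-full as well, since each mixture is contained in a mixture of maximal options. Hence, for unboundedly many $\delta\in C$, the generic filter contains a subset of some $R_{\delta,j}$.

In the extension, take the closures of the members of the generic filter in the new space $\Omega$. They have the finite intersection property, so they have a common point $x$. The definition of $R_{\delta,j}$ gives a closed set in the extension too, so $x$ is as required.
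\end{proof}

\paragraph{Iterations.}
We use the Boolean form of countable support iteration. An \textit{iteration} of length $\lambda\leq\omega_2$ with iterands $\dot\QQ_\alpha$ is a sequence $\langle\BB_\alpha:\alpha\leq\lambda\rangle$ of complete Boolean algebras, each a complete subalgebra of the later ones, which is formed as follows. The algebra $\BB_0$ is trivial, and $\BB_{\alpha+1}$ is the completion of $\BB_\alpha*\dot\QQ_\alpha$. At limits of uncountable cofinality we complete the union of the earlier algebras. At limits of cofinality $\omega$ we complete the inverse limit.

To be explicit about the last case, let $p\rest\beta$ denote the least element of $\BB_\beta$ above $p$. Note that $(q\wedge p)\rest\beta=q\wedge(p\rest\beta)$ for $q\in\BB_\beta$. The inverse limit at $\alpha$ consists of all \textit{threads}, ordered coordinatewise. These are the sequences $\langle p_\beta:\beta<\alpha\rangle$ of non-zero $p_\beta\in\BB_\beta$ with $p_\gamma\rest\beta=p_\beta$ for $\beta<\gamma$. A thread is determined by any cofinal set of its terms, and in $\BB_\alpha$ it is their infimum. We write $G_\alpha$ for the generic filter on $\BB_\alpha$.

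\section{Result}

\begin{mainthm}
If\/ {\rm\textsf{ZFC}} is consistent, then so is {\rm\textsf{ZFC}} together with the statement that the Rudin--Keisler ordering has a least element.

More precisely, let $\U$ be any Ramsey ultrafilter of\/ $\mathbf L$. There is a cardinal-preserving forcing extension of\/ $\mathbf L$ in which $\mathfrak c=\omega_2$, the filter $\gU$ is a Ramsey ultrafilter, and $\gU\RK\W$ for every ultrafilter $\W$.
\end{mainthm}

The model is $\V[G]$, where $G$ is generic for an iteration $\langle\BB_\alpha:\alpha\leq\omega_2\rangle$ with the following two properties:
\begin{itemize}
\item[(I1)] Each iterand is forced to be trivial or of the form $\QQ(\bar A,\Pi)$.
\item[(I2)] Whenever $\bar A\in\V[G]$ and $\Pi\in\V[G]$ is a pattern system for $\bar A$, there are cofinally many $\alpha\in\omega_2$ such that the $\alpha$-th iterand is $\QQ(\bar A,\Pi)$, as computed in $\V[G_\alpha]$.
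\end{itemize}
The next three results show that an iteration with (I1) preserves $\U$ and all cardinals, and that (I2) can be arranged.

\begin{prp}\label{prp:proper}
Every forcing notion $\QQ=\QQ(\bar A,\Pi)$ is $\bar c$-proper.
\end{prp}

\begin{proof}
Let $N$ be a good model containing $\QQ$. By elementarity, we may assume that $\bar A,\Pi\in N$. Put $\delta:=N\cap\omega_1$ and $c:=c_\delta$. By Lemma~\ref{lem:goodramsey}, $\gU$ is a Ramsey ultrafilter. Let $T\in\QQ\cap N$ and let $\langle\dot H_m:m\in\omega\rangle$ be a nested sequence. By Lemma~\ref{lem:criterion}, it is enough to find an extension of $T$ that answers this sequence. Let $\langle D_m:m\in\omega\rangle$ list the open dense subsets of $\QQ$ in $N$. By Lemma~\ref{lem:basic}(i), fix $j_0$ such that $T$ is $(\delta,j_0)$-full.

For $u\in\F$, consider the finitely many functions
\[\pi\rest\big(\omega_1\times(Y(u')\setminus Y(u''))\big),\qquad\text{where }\emptyset\neq u'\subseteq u''\subseteq u\text{ and }\pi\in\Pi(u').\]
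Let $\Sigma(u)$ be the finite set of all functions that are unions of some of these, including the empty function. The map $\Sigma$ belongs to $N$, and
\begin{equation}\label{eq:sigma}
\bigcup_{j_0\leq i<a}o_i\in\Sigma(c(a))\quad\text{whenever }o_i\in O^\delta_i\text{ for }j_0\leq i<a.
\end{equation}

\begin{claim}{}
Let $S\in N$ be $(\delta,j_0)$-full and let $m\in\omega$. For $\U$-almost all $a$, there is a $(\delta,j_0)$-full set $S'\subseteq S$ which is a finite union of members of $D_m\cap N$, each forcing $a\in Z(\dot H_m)$.
\end{claim}

\noindent{\it Proof of Claim.}
Call $\sigma\in\Sigma(u)$ \textit{viable} if $S\cap[\sigma]\in\QQ$. For viable $\sigma$, let $X_{u,\sigma}$ be the set of all $a$ for which there are $S_\sigma\in D_m$ and $w_\sigma\in[\omega_1]^{<\omega}$ with
\[S_\sigma\subseteq S\cap[\sigma]\quad\text{and}\quad S_\sigma\Vdash\dot H_m(u,a)=w_\sigma.\]
Since $\dot H_m$ names a request, $X_{u,\sigma}$ is positive, and so it belongs to $\gU$. Whenever $a\in X_{u,\sigma}$ for all viable $\sigma\in\Sigma(u)$, choose such $S_\sigma$ and $w_\sigma$, and choose $\xi_\sigma$ and $j_\sigma$ such that $S_\sigma$ is $(\xi_\sigma,j_\sigma)$-full. Put
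\[H(u,a):=\bigcup_{\sigma\text{ viable}}\big(w_\sigma\cup\{\xi_\sigma\}\cup\{0,\dots,j_\sigma\}\big).\]
We make these choices, for all $u$ and $a$, by a function in $N$. Then $H$ is a request in $N$, so $Z(H)\in\gU$.

Let $a\in Z(H)\cap A_\delta$ with $a\geq j_0$. Let $S'$ be the union of the sets $S_\sigma$ chosen for $\langle c(a),a\rangle$. Each of them lies in $D_m\cap N$. Since $H(c(a),a)\subseteq c(a+1)$, each of them forces $a\in Z(\dot H_m)$ and, by Lemma~\ref{lem:basic}(i), is $(\delta,a+1)$-full.

It remains to see that $S'$ contains an extension of every $(\delta,j_0)$-mixture. Since $a\in A_\delta$, the block $E^\delta_a$ is empty. So the mixture has the form $\sigma\cup\tau$, where $\sigma$ is as in~\eqref{eq:sigma} and $\tau$ is a $(\delta,a+1)$-mixture. The set $S\cap[\sigma]$ is $(\delta,a)$-full, so $\sigma$ is viable. Some $x\in S_\sigma$ extends $\tau$, and $x$ also extends $\sigma$ because $S_\sigma\subseteq[\sigma]$. This proves the Claim.

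\medskip
We now describe a strategy for the Maiden. She starts with $T_0:=T$. In round $m$ she has a $(\delta,j_0)$-full set $T_m\in N$, and she plays a member of $\U$ given by the Claim for $T_m$ and $m$. When Death answers $a_m$, she takes the corresponding $S'$ as $T_{m+1}$. As a finite union of members of $N$, it lies in $N$.

Take a play won by Death, and let $T^*:=\bigcap_mT_m$. By compactness, $T^*$ is $(\delta,j_0)$-full. By Lemma~\ref{lem:basic}(ii), $T^*$ forces, for each $m$, that the generic filter meets $D_m\cap N$ and that $a_m\in Z(\dot H_m)$. Since the sequence is nested, $T^*$ forces $\{a_l:l\geq m\}\subseteq Z(\dot H_m)$. Hence $T^*$ answers the sequence.
\end{proof}

Consider an iteration in $\V$ and a good model $N$ of $\V$ containing it. For $\alpha\in N$, let $\gd^N_\alpha\in\BB_\alpha$ be the Boolean value of the statement that $G_\alpha$ is $N$-good. Thus $\gd^N_0=1$.

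\begin{prp}\label{prp:iteration}
Suppose that all iterands of $\langle\BB_\alpha:\alpha\leq\lambda\rangle$ are forced to be $\bar c$-proper. Then for every good model $N$ containing the iteration, all $\beta\leq\alpha\leq\lambda$ in $N$, and all $p\in\BB_\alpha\cap N$,
\[(\gd^N_\alpha\wedge p)\rest\beta\ \geq\ \gd^N_\beta\wedge(p\rest\beta).\tag*{$(*)_\alpha$}\]
In particular, each $\BB_\alpha$ preserves $\omega_1$ and forces that $\gU$ is a Ramsey ultrafilter.
\end{prp}

\begin{proof}
The last sentence follows from the case $\beta=0$, by Lemmata~\ref{lem:oracle} and~\ref{lem:goodramsey}. We prove $(*)_\alpha$ by induction on $\alpha$, for all $N$ at once. We may assume that $\beta<\alpha$. It is enough to show that if $q\in\BB_\beta$ is non-zero and $q\leq\gd^N_\beta\wedge(p\rest\beta)$, then $q\wedge p$ has an $N$-good extension in $\BB_\alpha$.

Let $\alpha=\gamma+1$. By $(*)_\gamma$, the element $q\wedge\gd^N_\gamma\wedge(p\rest\gamma)$ is non-zero. If $G_\gamma$ contains it, then $N[G_\gamma]$ is good and contains a condition of the $\gamma$-th iterand which forces $p\in G_\alpha$. This condition has an $N[G_\gamma]$-good extension, and the successor step follows.

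Now let $\alpha$ be a limit ordinal. We show that for any nested sequence $\langle\dot H_m:m\in\omega\rangle$ of $\BB_\alpha$-names, $q\wedge p$ has an extension answering it. This suffices: the case $\beta=0$ verifies the hypothesis of Lemma~\ref{lem:criterion}, and we can then use the nested sequence provided by that lemma.

Choose $\beta=\alpha_0<\alpha_1<\dots$ in $N$, cofinal in $N\cap\alpha$. Let $P$ be the set of threads if $\cf\alpha=\omega$, and the set of non-zero elements of $\bigcup_{\gamma<\alpha}\BB_\gamma$ otherwise. In both cases $P$ is dense in $\BB_\alpha$, and
\begin{equation}\label{eq:inf}
r=\bigwedge_{n\in\omega}r\rest\alpha_n\quad\text{for all }r\in P\cap N.
\end{equation}
Let $\langle D_m:m\in\omega\rangle$ list the dense subsets of $P$ in $N$. A \textit{run} is a finite or infinite sequence of pairs $\langle p_m,a_m\rangle$ such that
\[p\geq p_0\geq p_1\geq\dots,\qquad a_0<a_1<\dots,\qquad p_m\in D_m\cap N,\qquad p_m\Vdash a_m\in Z(\dot H_m).\]
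Here and below, $Z$ refers to the ladder at $N\cap\omega_1$. The \textit{trace} of a run is the set of its numbers $a_m$. In $\V[G_{\alpha_n}]$, a run is an \textit{$n$-run} if $p_m\rest\alpha_n\in G_{\alpha_n}$ for all its terms, and it is \textit{complete} if its trace is in $\gU$.

\begin{claim}{ 1}
If $G_{\alpha_n}$ is $N$-good and contains $p\rest\alpha_n$, then in $\V[G_{\alpha_n}]$ every finite $n$-run extends to a complete $n$-run.
\end{claim}

\noindent{\it Proof of Claim 1.}
Consider an $n$-run of length $m$. Let $r$ be its last condition, or $r=p$ if $m=0$. For $u\in\F$ and $a\in\omega$, choose, if possible, $r'\leq r$ in $D_m$ and $w\in[\omega_1]^{<\omega}$ with
\[r'\rest\alpha_n\in G_{\alpha_n}\quad\text{and}\quad r'\Vdash\dot H_m(u,a)=w,\]
and put $H(u,a):=w$. We make the choices by a function in $N[G_{\alpha_n}]$. For fixed $u$ and $A\in\U$, densely many conditions below $r$ lie in $D_m$ and force a value for $\dot H_m(u,a)$ for some $a\in A$. One of them has its projection in $G_{\alpha_n}$. So $H$ is a request, and $Z(H)\in\gU$.

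For $a\in Z(H)$, the condition $r'$ chosen for $\langle c_{N\cap\omega_1}(a),a\rangle$ lies in $N[G_{\alpha_n}]\cap\V=N$ and forces $a\in Z(\dot H_m)$. Thus, for $\U$-almost all $a$, the $n$-run can be prolonged by a pair $\langle r',a\rangle$. This describes a strategy for the Maiden. By Lemma~\ref{lem:goodramsey}, Death wins some play against it, and such a play yields a complete $n$-run. This proves Claim~1.

\medskip
By Claim~1, there are a non-zero $q'\leq q$ in $\BB_\beta$ and $A\in\U$ such that $q'$ forces that the trace of some $0$-run includes $A$. Choose a second good model $N'$ of $\V$ which contains the iteration, $N$, $p$, $q'$, $A$ and the sequences of the $\alpha_n$, $D_m$ and $\dot H_m$. Choose $A^*\in\U$ such that $A^*\subseteq A$ and $A^*\subseteq^*B$ for all $B\in\U\cap N'$. Call an $n$-run $\rho$ \textit{suitable} if $G_{\alpha_n}$ is both $N$-good and $N'$-good, $\rho\in N'[G_{\alpha_n}]$, and the trace of $\rho$ includes $A^*$.

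\begin{claim}{ 2}
Let $\rho=\langle\langle p_m,a_m\rangle:m\in\omega\rangle$ be a suitable $n$-run in $\V[G_{\alpha_n}]$. There are $k\geq n$ and $r\in\BB_{\alpha_{n+1}}$ such that $r\rest\alpha_n\in G_{\alpha_n}$ and $r$ forces that $\rho\rest(k+1)$ extends to a suitable $(n+1)$-run.
\end{claim}

\noindent{\it Proof of Claim 2.}
Let $k\in\omega$. By $(*)_{\alpha_{n+1}}$ for $N$, the projection of $\gd^N_{\alpha_{n+1}}\wedge(p_k\rest\alpha_{n+1})$ to $\BB_{\alpha_n}$ lies in $G_{\alpha_n}$. By Claim~1, there are therefore $r_k\in\BB_{\alpha_{n+1}}$ below this element and $B_k\in\U$ such that $r_k\rest\alpha_n\in G_{\alpha_n}$ and
\[r_k\Vdash\text{``}\rho\rest(k+1)\text{ extends to an }(n+1)\text{-run whose trace includes }B_k\text{''}.\]
Choose the sequence $\langle\langle r_k,B_k\rangle:k\in\omega\rangle$ in $N'[G_{\alpha_n}]$. Since $\gU$ is a Ramsey ultrafilter in $\V[G_{\alpha_n}]$, there is $B\in\U$, contained in the trace of $\rho$, such that
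\[B\setminus(a_k+1)\subseteq B_k\quad\text{whenever }a_k\in B.\]
We may choose $B$ in $N'[G_{\alpha_n}]$. Then $B$ and all the $r_k$ lie in $N'$, and in particular $A^*\subseteq^*B$. Fix $k\geq n$ with $a_k\in B$ and $A^*\setminus a_k\subseteq B$. As the trace of $\rho$ includes $A^*$, we get
\[A^*\subseteq\{a_0,\dots,a_k\}\cup B_k.\]
Let $r:=r_k\wedge\gd^{N'}_{\alpha_{n+1}}$. By $(*)_{\alpha_{n+1}}$ for $N'$, we have $r\rest\alpha_n\in G_{\alpha_n}$. By elementarity, $r$ forces that a run as promised by $r_k$ exists in $N'[G_{\alpha_{n+1}}]$. Such a run is suitable. This proves Claim~2.

\medskip
We now construct non-zero $q_n\in\BB_{\alpha_n}$ and names $\dot\rho_n$ such that $q_n$ forces $\dot\rho_n$ to be a suitable $n$-run, $q_{n+1}\rest\alpha_n=q_n$, and $q_{n+1}$ forces $\dot\rho_{n+1}\rest(n+1)=\dot\rho_n\rest(n+1)$.

Let $q_0:=q'\wedge\gd^{N'}_\beta$. It is non-zero by $(*)_\beta$ for $N'$, and $\dot\rho_0$ exists by elementarity. Given $q_n$ and $\dot\rho_n$, take a maximal antichain of conditions $s\leq q_n$ in $\BB_{\alpha_n}$, each of which decides witnesses $k_s$ and $r_s$ for Claim~2 as well as $\dot\rho_n\rest(k_s+1)$. Put $q_{n+1}:=\bigvee_s(s\wedge r_s)$. Since $s\leq r_s\rest\alpha_n$, we have $q_{n+1}\rest\alpha_n=q_n$, and Claim~2 provides $\dot\rho_{n+1}$.

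The $q_n$ determine a thread at $\sup_n\alpha_n\leq\alpha$, so $q^*:=\bigwedge_nq_n$ is non-zero. Let $G_\alpha$ contain $q^*$. The runs $\rho_n$ converge to an infinite run $\langle\langle p_m,a_m\rangle:m\in\omega\rangle$. Its trace includes $A^*$, because each $a\in A^*$ occurs among the first $a+1$ terms of $\rho_a$, and these terms are never changed afterwards. For $n\geq m$ we have $p_m\rest\alpha_n\in G_\alpha$, so $p_m\in G_\alpha$ by~\eqref{eq:inf}. Hence $G_\alpha$ contains $p$ and is $N$-generic. Moreover, $A^*\subseteq^*\{a_l:l\geq m\}\subseteq Z(H_m)$ for every $m$. Thus $q^*\leq q\wedge p$ answers the nested sequence.
\end{proof}

\begin{lem}\label{lem:cc}
Let $\langle\BB_\alpha:\alpha\leq\lambda\rangle$ satisfy {\rm(I1)}. Then each $\BB_\alpha$ has the $\omega_2$-c.c.\ and size at most $\omega_2$. If $\alpha<\omega_2$, then $\BB_\alpha$ forces {\rm\textsf{CH}}.
\end{lem}

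\begin{proof}
We argue by induction on $\alpha$. Let $\alpha<\omega_2$. For $\gamma<\alpha$, the $\gamma$-th iterand is forced to have size at most $\omega_1$. So there are $r_{\gamma,\zeta}\in\BB_{\gamma+1}$, $\zeta\in\omega_1$, such that the non-zero elements $r\wedge r_{\gamma,\zeta}$ with $r\in\BB_\gamma$ are dense in $\BB_{\gamma+1}$.

For $i\in\omega_2$, let $p_i\in\BB_\alpha$ be non-zero, and let $\dot x_i$ be a $\BB_\alpha$-name for a subset of $\omega$. Choose good models $N_i$ containing $p_i$ and $\dot x_i$ and the following common parameters: the iteration, $\alpha$, the family of the $r_{\gamma,\zeta}$, and a surjection from $\omega_1$ onto $\alpha+1$. By \textsf{CH}, there are $i\neq j$ and an isomorphism $h:N_i\to N_j$ which fixes the common parameters and maps $p_i,\dot x_i$ to $p_j,\dot x_j$. It fixes the countable ordinals of $N_i$, and hence all ordinals in $N_i\cap(\alpha+1)$.

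By Propositions~\ref{prp:proper} and~\ref{prp:iteration}, $p_i$ has an $N_i$-generic extension. Let $G_\alpha$ contain it. We show by induction on $\gamma\in N_i\cap(\alpha+1)$ that
\[r\in G_\gamma\cap N_i\implies h(r)\in G_\gamma.\]
By $N_i$-genericity, it is enough to consider $r$ from a dense set that belongs to $N_i$. The successor step follows from $h(r\wedge r_{\gamma,\zeta})=h(r)\wedge r_{\gamma,\zeta}$. At limits of uncountable cofinality, we may take $r$ from an earlier algebra. If $\cf\gamma=\omega$ and $r$ is a thread, then $h(r)$ is a thread, and it is the infimum of the elements $h(r)\rest\eta=h(r\rest\eta)$ for $\eta\in N_i\cap\gamma$.

It follows that $p_j\in G_\alpha$ and $\dot x_i[G_\alpha]=\dot x_j[G_\alpha]$. So the $p_i$ do not form an antichain, and no condition forces $\omega_2$ names to denote distinct reals.

For $\alpha=\omega_2$, let non-zero $p_i\in\bigcup_{\gamma<\omega_2}\BB_\gamma$ be given for $i\in\omega_2$. For $i$ of cofinality $\omega_1$, choose a non-zero $r_i\leq p_i\rest i$ in some $\BB_\gamma$ with $\gamma<i$. By Fodor's lemma, the same $\gamma$ works for stationarily many $i$. By the $\omega_2$-c.c.\ of $\BB_\gamma$, there are $i<j$ among them with $p_i\in\BB_j$ and $r_i\wedge r_j\neq0$. Then $r_i\wedge r_j\wedge p_i$ is a non-zero element of $\BB_j$ below $p_j\rest j$, so $p_i$ and $p_j$ are compatible.

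In all cases $\BB_\alpha$ has a dense subset of size at most $\omega_2^{\omega}=\omega_2$. By the chain condition, $|\BB_\alpha|\leq\omega_2^{\omega_1}=\omega_2$.
\end{proof}

Each pair $\langle\bar A,\Pi\rangle$ is coded by a subset of $\omega_1$. The blocks of $\bar A$ and the property of being a pattern system are absolute. By Lemma~\ref{lem:cc}, each $\BB_\alpha$ has at most $\omega_2$ names for subsets of $\omega_1$, up to equivalence, and every subset of $\omega_1$ in $\V[G]$ lies in some $\V[G_\alpha]$ with $\alpha<\omega_2$. Hence the usual book-keeping produces an iteration satisfying (I1) and (I2).

From now on we work in $\V[G]$. All cardinals are preserved, $\mathfrak c\leq\omega_2$, and $\gU$ is a Ramsey ultrafilter. By (I2) and Lemma~\ref{lem:generic}, the following holds:
\begin{itemize}
\item[$(\dagger)$] For every $\bar A$, every pattern system $\Pi$ for $\bar A$ and every unbounded $C\subseteq\omega_1$, some $x\in\Omega$ follows $\Pi$ at unboundedly many $\delta\in C$.
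\end{itemize}

\begin{lem}\label{lem:tails}
If $\W$ is an ultrafilter with $\gU\not\RK\W$, then there is a sequence $\bar A$ all of whose tails $Y^\delta_j$ belong to $\W$.
\end{lem}

\begin{proof}
We choose $A_\delta$ by recursion. The sets $Y(c_\delta(a))$, $a\in\omega$, depend only on the earlier choices. Each of them is cofinite or an earlier tail, so it belongs to $\W$. By (Y1), they form a decreasing sequence with empty intersection. Put $h(n):=a$ for $n\in Y(c_\delta(a))\setminus Y(c_\delta(a+1))$, and $h(n):=0$ for $n\notin Y(c_\delta(0))$. Since $h(\W)\neq\gU$, there is $A_\delta\in\U$ with $h^{-1}[A_\delta]\notin\W$. Then $Y^\delta_j=Y(c_\delta(j))\setminus h^{-1}[A_\delta]\in\W$ for all $j$.
\end{proof}

The following proposition shows that the hypothesis of this lemma is never satisfied.

\begin{prp}\label{prp:image}
If all tails of some sequence $\bar A$ belong to the ultrafilter $\W$, then $\gU\RK\W$.
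\end{prp}

\begin{proof}
We apply $(\dagger)$ twice.

\paragraph{The first pattern system.}
For $u\in\F$ and $t\in M(u)$, let $\pi^u_t$ be the function given by
\[\pi^u_t(\alpha,n):=t(\alpha)\quad\text{for }n\in\omega\text{ and }\alpha\in d(u,n).\]
Put $\Pi_1(u):=\{\pi^u_t:t\in M(u)\}$. Since $d_\xi(n)=d(c_\xi(i),n)$ for $n\in E^\xi_i$, property (P) follows from (b) and (c) of (Y2). By $(\dagger)$, there are $x\in\Omega$ and an unbounded $C\subseteq\omega_1$ such that $x$ follows $\Pi_1$ at every $\delta\in C$.

Define $e:\omega_1\to2$ by $e(\alpha)=0$ if and only if $\{n:x(\alpha,n)=0\}\in\W$. By Lemma~\ref{lem:kurepa}, choose $b\in\mathcal B$ such that $\Lambda:=\Delta(e,b)$ is uncountable. Let
\[X_\alpha:=\{n\in\omega:x(\alpha,n)\neq b(\alpha)\}\quad\text{for }\alpha\in\dom b,\]
and let $X_\alpha:=\emptyset$ for all other $\alpha$. Then $X_\alpha\in\W$ for every $\alpha\in\Lambda$.

The set $\bigcap_{\alpha\in\Lambda}U_\alpha$ is almost contained in every member of the ultrafilter $\gU$, so it is finite. Fix $k\in\omega$ such that
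\begin{equation}\label{eq:empty}
\bigcap_{\alpha\in\Lambda}(U_\alpha\setminus k)=\emptyset.
\end{equation}

\paragraph{The second pattern system.}
For $u\in\F$ and $v\leq\nu(u)$, let $\tau^u_v$ be the function with constant value $v$ on the set
\[\big\{\langle0,n\rangle:\ \forall\beta\in d(u,n)\ (n\in X_\beta\implies v\in U_\beta\setminus k)\big\}.\]
Put $\Pi_2(u):=\{\tau^u_v:v\leq\nu(u)\}$. To check (P), let $\xi\in u$ be infinite and $\emptyset\neq E^\xi_i\subseteq Y(u)$. By (a) and (c) of (Y2), we have $\nu(u)\leq\nu(c_\xi(i))$ and $d(c_\xi(i),n)\subseteq d(u,n)$ for $n\in E^\xi_i$. Hence
\[\tau^u_v\rest(\xi\times E^\xi_i)\subseteq\tau^{c_\xi(i)}_v\in\Pi_2(c_\xi(i)).\]
By $(\dagger)$, some $y\in\Omega$ follows $\Pi_2$ at unboundedly many $\delta\in C$. Let $f(n):=y(0,n)$ if this value is finite, and $f(n):=0$ otherwise.

\begin{claim}{}
For every $\alpha\in\Lambda$ there is a tail $Y^\delta_j$ such that $f[X_\alpha\cap Y^\delta_j]\subseteq U_\alpha\setminus k$.
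\end{claim}

\noindent{\it Proof of Claim.}
Choose $\delta>\alpha$ such that $x$ follows $\Pi_1$ at $\delta$ and $y$ follows $\Pi_2$ at $\delta$. Choose $j$ so large that $x$ and $y$ extend maximal options of their respective systems on all blocks $E^\delta_i$ with $i\geq j$, and that
\[|c_\delta(j)|\geq k\quad\text{and}\quad\{\alpha\}\cup\Delta(e_\delta,b)\subseteq c_\delta(j).\]
This is possible because $\Delta(e_\delta,b)$ is finite. Let $i\geq j$ be such that $E:=E^\delta_i$ is non-empty, and put $u:=c_\delta(i)$.

There is $t\in M(u)$ with $x(\beta,n)=t(\beta)$ for all $n\in E$ and $\beta\in d(u,n)$. By~\eqref{eq:ladder} and the definition of $M(u)$, we have $\Delta(t,e_\delta)\subseteq u$. Therefore $w:=\Delta(t,b)\subseteq u$. Since $u\subseteq d(u,n)$, it follows that
\begin{equation}\label{eq:w}
\{\beta\in d(u,n):n\in X_\beta\}=w\quad\text{for every }n\in E.
\end{equation}
The right-hand side does not depend on $n$. So the option $\tau^u_v\rest(\delta\times E)$ has domain $\{0\}\times E$ if $v\in U_\beta\setminus k$ for all $\beta\in w$, and it is empty otherwise. The first case occurs for $v=\nu(u)$, since $w\subseteq u$ and $|u|\geq k$. Hence the empty function is not a maximal option. Consequently $f$ is constant on $E$, and its value there lies in $U_\beta\setminus k$ for all $\beta\in w$.

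If $X_\alpha$ meets $E$, then $\alpha\in w$ by~\eqref{eq:w}, because $\alpha\in u$. In that case $f[E]\subseteq U_\alpha\setminus k$. This proves the Claim.

\medskip
For $\alpha\in\Lambda$, both $X_\alpha$ and the tail given by the Claim belong to $\W$, so $U_\alpha\setminus k\in f(\W)$. By~\eqref{eq:empty}, $f(\W)$ is non-principal. Since $\Lambda$ is unbounded, $f(\W)$ includes $\U$. Thus $f(\W)=\gU$.
\end{proof}

By Lemma~\ref{lem:tails} and Proposition~\ref{prp:image}, $\gU$ lies below every ultrafilter of $\V[G]$. Since \textsf{CH} gives non-isomorphic Ramsey ultrafilters, it fails in $\V[G]$, and so $\mathfrak c=\omega_2$. This completes the proof of the {\sc Main Theorem}.\hfill$\dashv$

\medskip
We close with some further properties of the model.

\begin{cor}
The following statements hold in $\V[G]$.
\begin{itemize}
\item[(i)] The ultrafilter $\gU$ is comparable with every ultrafilter. Up to isomorphism, it is the only Ramsey ultrafilter.
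\item[(ii)] Every family of ultrafilters has a Rudin--Keisler lower bound, although there are $2^{\mathfrak c}$ near-coherence classes.
\item[(iii)] Let $\mathfrak N$ be $\omega$ with all finitary relations and functions. The ultrapower of\/ $\mathfrak N$ by $\gU$ embeds elementarily into every proper elementary extension of\/ $\mathfrak N$.
\item[(iv)] The class of Hausdorff spaces all of whose powers are countably compact is closed under arbitrary products.
\end{itemize}
\end{cor}

\begin{proof}
Part (i) holds because Ramsey ultrafilters are minimal. For (ii), the Ramsey ultrafilter $\gU$ has $\omega_1$ generators. So $\mathfrak d=\mathfrak u=\omega_1$, and $\mathfrak d\leq\mathfrak u$ implies that there are $2^{\mathfrak c}$ near-coherence classes~\cite{bb}.

For (iii), the type of a non-standard element $a$ is an ultrafilter $\W$. If $f(\W)=\gU$, then $f(a)$ generates an elementary submodel isomorphic to the ultrapower by $\gU$.

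For (iv), call a space $\W$-compact if every sequence in it has a $\W$-limit. By Ginsburg and Saks~\cite{gs}, all powers of a Hausdorff space are countably compact if and only if it is $\W$-compact for some ultrafilter $\W$. A $\W$-compact space is $f(\W)$-compact for every $f$. Hence the class in question consists of the $\gU$-compact Hausdorff spaces. It is closed under products, since limits are computed coordinatewise.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{abraham} U.~Abraham. Proper forcing. In \textit{Handbook of Set Theory}, pages 333--394. Springer, 2010.

\bibitem{bb} T.~Banakh and A.~Blass. The number of near-coherence classes of ultrafilters is either finite or $2^{\mathfrak c}$. In \textit{Set Theory: Centre de Recerca Matem\`atica Barcelona, 2003--2004}, pages 257--273. Birkh\"auser, 2006.

\bibitem{blass} A.~Blass. Near coherence of filters, I: Cofinal equivalence of models of arithmetic. \textit{Notre Dame J. Formal Logic}, 27:579--591, 1986.

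\bibitem{bs} A.~Blass and S.~Shelah. There may be simple $P_{\aleph_1}$- and $P_{\aleph_2}$-points and the Rudin--Keisler ordering may be downward directed. \textit{Ann. Pure Appl. Logic}, 33:213--243, 1987.

\bibitem{but} E.~Butkovi\v{c}ov\'a. A remark on incomparable ultrafilters in the Rudin--Keisler order. \textit{Proc. Amer. Math. Soc.}, 112:577--578, 1991.

\bibitem{gs} J.~Ginsburg and V.~Saks. Some applications of ultrafilters in topology. \textit{Pacific J. Math.}, 57:403--418, 1975.

\bibitem{goto} T.~Goto. The comparability numbers and the incomparability numbers. arXiv:2302.08040, 2023.

\bibitem{cst} L.~Halbeisen. \textit{Combinatorial Set Theory: With a Gentle Introduction to Forcing}. Springer, second edition, 2017.

\bibitem{hho} L.~Halbeisen, S.~Horvath, and T.~\"Ozalp. There may be exactly $n$ $Q$-points. arXiv:2507.15123, 2025.

\bibitem{hhs} L.~Halbeisen, S.~Horvath, and S.~Shelah. A unique $Q$-point and infinitely many near-coherence classes of ultrafilters. arXiv:2505.17960, 2025.

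\bibitem{hvm90} K.~P. Hart and J.~van Mill. Open problems on $\beta\omega$. In \textit{Open Problems in Topology}, pages 97--125. North-Holland, 1990.

\bibitem{hvm} K.~P. Hart and J.~van Mill. Problems on $\beta\mathbb N$. \textit{Topology Appl.}, 364:109092, 2025.

\bibitem{hindman} N.~Hindman. Is there a point of $\omega^*$ that sees all others? \textit{Proc. Amer. Math. Soc.}, 104:1235--1238, 1988.

\bibitem{jech} T.~Jech. \textit{Set Theory}. Springer, third millennium edition, 2003.

\bibitem{kunen} K.~Kunen. Ultrafilters and independent sets. \textit{Trans. Amer. Math. Soc.}, 172:299--306, 1972.

\bibitem{proper} S.~Shelah. \textit{Proper and Improper Forcing}. Springer, second edition, 1998.

\bibitem{nwd} S.~Shelah. There may be no nowhere dense ultrafilter. In \textit{Logic Colloquium '95}, Lecture Notes in Logic 11, pages 305--324. Springer, 1998.

\bibitem{sr} S.~Shelah and M.~E. Rudin. Unordered types of ultrafilters. \textit{Topology Proc.}, 3:199--204, 1978.

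\end{thebibliography}

\end{document}
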